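\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[margin=1.02in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\D}{\mathbb D}
\newcommand{\Hh}{\mathbb H}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Chat}{\widehat{\mathbb C}}
\newcommand{\Haus}{\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\cB}{\overline B}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Capa}{Cap}

\title{The Hayman--Wu property is a covering condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

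\begin{document}
\maketitle

\begin{abstract}
We characterize the plane domains whose universal covering maps satisfy the
Hayman--Wu theorem. Preimages of lines have uniformly bounded length exactly
when the part of the complement within distance $r$ of one of its points can
never be covered by disks with collinear centers and total radius much
smaller than $r$.
\end{abstract}

\section{Introduction}

For a hyperbolic domain $\Omega\subset\Chat$, put
\[
  H(\Omega):=\sup\left\{\Haus^1\!\left(F^{-1}(L\cap\Omega)\right):
  \substack{F:\D\to\Omega\text{ a universal covering map},\\
  L\subset\C\text{ a line}}\right\}.
\]
Following Fern\'andez \cite{Fernandez}, we call $\Omega$ a \emph{Hayman--Wu
domain} if $H(\Omega)<\infty$. To describe these domains, write
$E=\C\setminus\Omega$, and let $R=\diam E$ if $\infty\in\Omega$ and $R=\infty$
otherwise. Define the content of a set $K$ along $L$ by
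\[
  \M_L(K):=\inf\Bigl\{\sum_jr_j:\ K\subset\bigcup_jB(x_j,r_j),\ x_j\in L\Bigr\},
\]
and let
\[
  \theta(\Omega):=\inf\left\{\frac{\M_L(E\cap\cB(\xi,r))}{r}:
  \xi\in E,\ 0<r<R,\ L\text{ a line}\right\}.
\]

\begin{theorem}\label{thm:main}
For every hyperbolic domain $\Omega\subset\Chat$,
\[
  H(\Omega)<\infty\quad\Longleftrightarrow\quad\theta(\Omega)>0.
\]
An upper bound for either of $H(\Omega)$ and $1/\theta(\Omega)$ yields an upper
bound for the other. The same statements hold if, in both definitions, $L$
runs over all lines and circles.
\end{theorem}

Simply connected domains have $H(\Omega)<\infty$ by the theorem of Hayman and
Wu \cite{HaymanWu}. For them Ivanisvili \cite{Ivanisvili} recently proved
$H(\Omega)\le\pi^2$, which is sharp by {\O}yma's examples \cite{OymaConstant}.
The question of what can replace simple connectivity goes back to Fern\'andez
and Hamilton \cite{FernandezHamilton}, who treated finitely connected domains
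without punctures. Fern\'andez \cite{Fernandez} showed that uniform perfectness
of the complement is necessary but not sufficient. He also settled the Denjoy
case $E\subset\R$, where the answer is Carleson's homogeneity condition
$\Haus^1(E\cap B(\xi,r))\ge cr$. Matsuzaki and Tao \cite{MatsuzakiTao} have
since found further equivalent conditions, again for Denjoy domains. We know
of no earlier criterion for general domains.

For compact $K\subset\R$ we have $\M_L(K)\ge\frac12\Haus^1(K)$, with equality
when $L=\R$, so Theorem~\ref{thm:main} contains the Denjoy case. It also
applies whenever the sets $E\cap\cB(\xi,r)$ have one-dimensional Hausdorff
content at least $cr$, and whenever none of them fits in a strip of width $cr$.
The versions for lines and for circles turn out to be different.

\begin{corollary}\label{cor:mobius}
There is a compact set $E\subset\T$ of length zero such that $\Chat\setminus E$
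is a Hayman--Wu domain. In particular, the Hayman--Wu property is not
M\"obius invariant.
\end{corollary}

The proof gives two more results. First, the constant $\pi^2$ survives in
every domain if the hyperbolic density $\rho_\Omega$ (of curvature $-1$) is
replaced by the Carath\'eodory density
\[
  c_\Omega(x)=2\sup\{|f'(x)|:\ f:\Omega\to\D\text{ holomorphic},\ f(x)=0\}.
\]

\begin{theorem}\label{thm:sharp}
Let $\Omega\subset\Chat$ be a domain with Green function
$g_\Omega(x,a)\sim\log(1/|x-a|)$, and let $L$ be a line or a circle. Then
\[
  \int_{L\cap\Omega}g_\Omega(x,a)\,c_\Omega(x)\,|dx|\le\pi^2,
  \qquad a\in\Omega.
\]
Consequently $H(\Omega)\le\pi^2\sup(\rho_\Omega/c_\Omega)$. The constant is
sharp in both inequalities.
\end{theorem}

Second, there is a criterion in every dimension. For a hyperplane
$L\subset\R^n$, define $\M_L$ with $r_j^{n-1}$ in place of $r_j$, and let
$\sigma$ be surface measure on $L$. Normalize Green functions by
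$-\Delta G_\Omega(\cdot,a)=\delta_a$, so that $g_\Omega=2\pi G_\Omega$ in the
plane. For a compact subset $K$ of a ball $B$, let $\Capa(K,B)$ be the largest
mass of a positive measure $\mu$ on $K$ whose potential satisfies $G_B\mu\le1$.

\begin{theorem}\label{thm:space}
Let $\Omega\subsetneq\R^n$, $n\ge2$, be a Greenian domain with complement $E$.
Then
\begin{equation}\label{eq:space}
  \sup_{L}\,\sup_{a\in\Omega}\int_{L\cap\Omega}
  \frac{G_\Omega(x,a)}{\dist(x,E)}\,d\sigma(x)<\infty
\end{equation}
if and only if there are $\tau,\theta\in(0,1]$ such that
\begin{align}
  \Capa\bigl(E\cap\cB(\xi,r/2),B(\xi,r)\bigr)&\ge\tau r^{n-2},\label{eq:CDC}\\
  \M_L\bigl(E\cap\cB(\xi,r)\bigr)&\ge\theta r^{n-1}\label{eq:content}
\end{align}
for all $\xi\in E$, all $r>0$, and all hyperplanes $L$.
\end{theorem}

Gradients of Green functions on hyperplanes were studied by Wu \cite{WuGreen}.
Absolute continuity of harmonic measure on hyperplanes, and on more general
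surfaces, was proved by Wu \cite{WuSingularity} under an exterior corkscrew
condition, and by Akman, Azzam, and Mourgoglou \cite{AAM} under a lower bound
on Hausdorff content.

We build on the contact selector of Ivanisvili \cite{Ivanisvili}, which refines
{\O}yma's reflection argument \cite{OymaHarmonic}. Its principle is that, of two
mirror points on the boundary of $\Omega\cap\Omega^*$, one can always be selected
on $\partial\Omega$, and that the selected points pay for $L\cap\Omega$. In
\cite{Ivanisvili} this is carried out with Riemann maps of the components of
$\Omega\cap\Omega^*$. Here we make the selection inside a maximum principle, where
connectivity plays no role. The result, Lemma~\ref{lem:selector}, is a density
$\kappa$ on $L\cap\Omega$, depending only on $\Omega\cap\Omega^*$, such that
\[
  \int_{L\cap\Omega}G_\Omega(x,a)\,\kappa(x)\,d\sigma(x)\le1.
\]
In the plane $\kappa\ge\frac2\pi c_\Omega$, which gives
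Theorem~\ref{thm:sharp}. Under \eqref{eq:CDC} and \eqref{eq:content}, a sum of
Green potentials in the manner of Hall's lemma \cite{Hall} shows that
$\kappa$ dominates a multiple of $1/\dist(\cdot,E)$. For the converse, we turn
an economical cover into a logarithmic barrier, using harmonic measure in a
Lipschitz domain slightly larger than a half-space. Comparisons of harmonic
measure on the two sides of a line have a long history in this subject; see
Garnett, Gehring, and Jones \cite{GGJ}, {\O}ksendal \cite{Oksendal}, and
\cite{WuSingularity,AAM}.

Points of $\R^n$ are written $z=(x,y)\in\R^{n-1}\times\R$. When $L$ is fixed we
take $L=\{y=0\}$, identify $x$ with $(x,0)$, and put
\[
  \Hh=\{y>0\},\qquad z^*=(x,-y),\qquad \delta(z)=\dist(z,E).
\]
Harmonic measure is denoted by $\omega_D(z,\cdot)$. Unless stated otherwise,
$c$ and $C$ are positive constants depending only on $n$. We use \cite{AG} for
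classical potential theory.

\section{The selector estimate for Green functions}

Let $\Omega\subsetneq\R^n$ be a Greenian domain. Call a function $s$
\emph{admissible} if it is harmonic in $\Omega\cap\Omega^*\cap\Hh$, satisfies
$|s|\le1$, and tends to zero at every point of $L\cap\Omega$. Its odd extension
is then harmonic in $\Omega\cap\Omega^*$. Define
\[
  \kappa(x)=\sup\{\partial_ys(x):s\text{ admissible}\},\qquad x\in L\cap\Omega.
\]
This function is nonnegative and lower semicontinuous.

\begin{lemma}[Selector lemma]\label{lem:selector}
For every $a\in\Omega$,
\begin{equation}\label{eq:selector}
  \int_{L\cap\Omega}G_\Omega(x,a)\,\kappa(x)\,d\sigma(x)\le1.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $L$ meets $\Omega$. Let $W$ be the interior of a finite union
of closed dyadic cubes in $\Omega$, large enough to contain $a$ and meet $L$.
The closure of $W\cap W^*$ has some distance $b>0$ from the complement of
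$\Omega\cap\Omega^*$. Put
\[
  \varphi(x,y)=\min\{1,2n|y|/b\}.
\]
Every admissible $s$ satisfies $|\nabla s|\le2n/b$ within distance $b/2$ of
$W\cap W^*$. Integrating along vertical segments gives
\begin{equation}\label{eq:sphi}
  |s|\le\varphi\quad\text{on }\overline{W\cap W^*}.
\end{equation}

\smallskip
\noindent\emph{Selection.}
The parts of $W$ above and below $L$ satisfy the exterior cone condition. Hence
there is a continuous function $u:\R^n\to[0,1]$ that is harmonic in
$W\setminus L$ and equals $\varphi$ elsewhere. Let $O=W\cap W^*\cap\Hh$. If
$z\in\partial O$, then at least one of $z,z^*$ lies outside $W\setminus L$, and
$u$ takes the value $\varphi(z)$ at that point. By \eqref{eq:sphi} and the maximum
principle,
\begin{equation}\label{eq:selection}
  s(z)\le u(z)+u(z^*),\qquad z\in O,
\end{equation}
for every admissible $s$.

\smallskip
\noindent\emph{The flux through the hyperplane.}
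Since $u=0$ on $L$, it is smooth up to $L\cap W$ from each side. Let $J\ge0$ be
the sum of its two normal derivatives, both directed away from $L$. The two
sides of \eqref{eq:selection} vanish on $L\cap W$, so $\kappa\le J$ there. Also
$\Delta u=J\sigma$ in $W$. Thus $1-u$ is a nonnegative superharmonic function in
$W$ with Riesz measure $J\sigma$, and the Riesz decomposition gives
\[
  \int_{L\cap W}G_W(x,a)\,\kappa(x)\,d\sigma(x)\le1-u(a)\le1.
\]
Now let $W$ increase to $\Omega$, so that $G_W$ increases to $G_\Omega$.
\end{proof}

\begin{remark}[Sharpness]
Take $\Omega=\{y>-1\}\subset\R^2$ and $a=0$. The function $s=y$ is admissible,
and $\int_\R G_\Omega(x,0)\,dx=\frac1{4\pi}\int_\R\log(1+4x^{-2})\,dx=1$. So
equality can occur in \eqref{eq:selector}.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
By M\"obius invariance we may take $L=\R$. Deleting $\infty$ from $\Omega$ does not
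change the Green function, and the case $a=\infty$ follows from the others by
Fatou's lemma. Given $x\in\R\cap\Omega$ and a holomorphic $f:\Omega\to\D$ with
$f(x)=0$, rotate $f$ so that $f'(x)\ge0$. On $\Omega\cap\Omega^*$ put
\[
  f_1(z)=\frac{f(z)+\overline{f(\overline z)}}2,
  \qquad
  s=\frac2\pi\arg\frac{1+f_1}{1-f_1}.
\]
Then $s$ is admissible and $\partial_ys(x)=\frac4\pi f'(x)$. Hence
$\kappa\ge\frac2\pi c_\Omega$, and \eqref{eq:selector} gives the first inequality.

Let $F:\D\to\Omega$ be a universal covering map with $F(0)=a$. Myrberg's formula
$g_\Omega(x,a)=\sum_{F(z)=x}\log(1/|z|)$ \cite[Chapter~XI]{Tsuji} and the
definition of $\rho_\Omega$ give
\begin{equation}\label{eq:Myrberg}
  \int_{L\cap\Omega}g_\Omega(x,a)\,\rho_\Omega(x)\,|dx|
  =\int_{F^{-1}(L\cap\Omega)}\frac{2\log(1/|z|)}{1-|z|^2}\,|dz|
  \ge\Haus^1\!\left(F^{-1}(L\cap\Omega)\right).
\end{equation}
This proves the second inequality. For simply connected domains
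$c_\Omega=\rho_\Omega$, so we recover the theorem of \cite{Ivanisvili}, and
sharpness follows from \cite{OymaConstant}.
\end{proof}

\section{The capacity density case}

In this section $\Omega\subsetneq\R^n$ is a Greenian domain with complement $E$,
the hyperplane $L$ is fixed, and $0<R\le\infty$. We assume that \eqref{eq:CDC}
holds for all $\xi\in E$ and $0<r<R$, and we use the weight
\begin{equation}\label{eq:q}
  q(z)=\frac{\min\{\delta(z),R\}^{n-1}}{\delta(z)^n}.
\end{equation}
Thus $q=1/\delta$ wherever $\delta\le R$.

\begin{lemma}\label{lem:sufficient}
If \eqref{eq:content} holds for all $\xi\in E$ and $0<r<R$, then
$\kappa\ge c\tau\theta q$ on $L\cap\Omega$. Consequently,
\[
  \int_{L\cap\Omega}G_\Omega(x,a)\,q(x)\,d\sigma(x)\le\frac C{\tau\theta},
  \qquad a\in\Omega.
\]
\end{lemma}

\begin{proof}
Fix $x_0\in L\cap\Omega$. By Lemma~\ref{lem:selector}, it is enough to bound
$\kappa(x_0)$ from below.

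\smallskip
\noindent\emph{One potential.}
Let $\zeta=(x,y)\in(E\cup E^*)\cap\Hh$, and let $I_\zeta\subset L$ be the
$(n-1)$-dimensional ball with center $x$ and radius $y$. Suppose that
$0<t\le y/2$ and $t<R$. By \eqref{eq:CDC}, reflected if necessary, there is a
measure $\mu$ on $(E\cup E^*)\cap\cB(\zeta,t/2)$ of mass $\tau t^{n-2}$ with
$G_{B(\zeta,t)}\mu\le1$. Put
\[
  p_{\zeta,t}=\frac ty\,G_\Hh\mu.
\]
This function is harmonic in $\Hh$ off the support of $\mu$, and it tends to zero
on $L$ and at infinity.

For $z,w\in\cB(\zeta,3t/4)$ we have
$G_\Hh(z,w)\le C(y/t)\,G_{B(\zeta,t)}(z,w)$. Indeed, for $n\ge3$ both Green
functions are comparable to $|z-w|^{2-n}$, while for $n=2$,
\[
  2\pi G_\Hh(z,w)\le\log\frac{2t}{|z-w|}+\log\frac{2y}t,
  \qquad
  G_{B(\zeta,t)}(z,w)\ge c\log\frac{2t}{|z-w|}\ge c\log\frac43.
\]
Thus $p_{\zeta,t}\le C$ on $\cB(\zeta,3t/4)$, where also
$\omega_\Hh(\cdot,I_\zeta)\ge c$. The maximum principle yields
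\begin{equation}\label{eq:p-upper}
  0\le p_{\zeta,t}\le C\omega_\Hh(\cdot,I_\zeta)\quad\text{in }\Hh.
\end{equation}
The normal derivative of $G_\Hh(\cdot,w)$ at $x_0$ is the Poisson kernel. For $w$
in the support of $\mu$ it is at least $cy|x_0-\zeta|^{-n}$. Therefore
\begin{equation}\label{eq:p-lower}
  \partial_yp_{\zeta,t}(x_0)\ge\frac{c\tau t^{n-1}}{|x_0-\zeta|^n}.
\end{equation}

\smallskip
\noindent\emph{Summation.}
Let $\xi\in E$ be a point nearest to $x_0$, and put
\[
  r=\tfrac14\min\{\delta(x_0),R\},\qquad K=E\cap\cB(\xi,r).
\]
If $\dist(\xi,L)>2r$, let $\zeta$ be whichever of $\xi,\xi^*$ lies in $\Hh$. Then
$cp_{\zeta,r}$ is admissible by \eqref{eq:p-upper}, and \eqref{eq:p-lower} gives
$\kappa(x_0)\ge c\tau q(x_0)$. This suffices, since $\theta\le1$.

Otherwise $K$ lies within distance $3r$ of $L$. Apply the Vitali covering lemma
to the balls $I_\zeta$ with $\zeta\in(K\cup K^*)\cap\Hh$. We obtain points
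$\zeta_j=(x_j,y_j)$ such that the $I_{\zeta_j}$ are disjoint and every $I_\zeta$
meets some $I_{\zeta_j}$ of at least half its radius. The balls
$B(x_j,4y_j)\subset\R^n$ then cover $K\setminus L$. Since also
$\M_L(K\cap L)\le C\sigma(K\cap L)$,
\begin{equation}\label{eq:vitali}
  \theta r^{n-1}\le\M_L(K)\le C\Bigl(\sigma(K\cap L)+\sum_jy_j^{n-1}\Bigr).
\end{equation}
By \eqref{eq:p-upper} and disjointness, the functions
\[
  s_N=c\Bigl(\omega_\Hh(\cdot,K\cap L)+\sum_{j\le N}p_{\zeta_j,y_j/2}\Bigr)
\]
are admissible, with $c$ independent of $N$. All points of $K\cup K^*$ lie within
$2\delta(x_0)$ of $x_0$. Hence \eqref{eq:p-lower} and \eqref{eq:vitali} give
\[
  \kappa(x_0)\ge\sup_N\partial_ys_N(x_0)
  \ge\frac{c\tau}{\delta(x_0)^n}\Bigl(\sigma(K\cap L)+\sum_jy_j^{n-1}\Bigr)
  \ge c\tau\theta q(x_0).\qedhere
\]
\end{proof}

For the converse we need two known facts about the region $D$ above the graph
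of a $1$-Lipschitz function on $\R^{n-1}$. The exterior cone condition gives
\begin{equation}\label{eq:cone}
  \omega_D\bigl(z,\partial D\cap B(\zeta,2t)\bigr)\ge c_0,
  \qquad \zeta\in\partial D,\quad z\in D\cap B(\zeta,t),
\end{equation}
with $c_0=c_0(n)>0$. Dahlberg's $L^2$ estimate for the Poisson kernel
\cite{Dahlberg,JerisonKenig} gives, for $z\in D$ and Borel sets
$S\subset\partial D$,
\begin{equation}\label{eq:Dahlberg}
  \omega_D(z,S)\le
  C\left(\frac{\Haus^{n-1}(S)}{\dist(z,\partial D)^{n-1}}\right)^{1/2}.
\end{equation}

\begin{lemma}\label{lem:necessary}
Suppose that
\[
  v(a):=\int_{L\cap\Omega}G_\Omega(x,a)\,q(x)\,d\sigma(x)\le M,
  \qquad a\in\Omega.
\]
Then \eqref{eq:content} holds for all $\xi\in E$ and $0<r<R$, with
$\theta=\exp(-C(1+M)/\tau)$.
\end{lemma}

\begin{proof}
Let $B=B(\xi,r)$, and cover $E\cap\cB$ by balls $B_j=B(x_j,r_j)$ with $x_j\in L$.
We may assume that every $B_j$ meets $E$ and that
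\[
  \varepsilon:=r^{1-n}\sum_jr_j^{n-1}<1.
\]

\smallskip
\noindent\emph{The enlarged half-space.}
Let $D=\{(x,y):y>-\delta(x)\}$. This domain contains $\Hh$, and it contains
$B(x,\delta(x)/2)$ for every $x\in L\cap\Omega$. Since $\delta(x_j)<r_j$, the points
$\zeta_j=(x_j,-\delta(x_j))\in\partial D$ satisfy $B_j\subset B(\zeta_j,2r_j)$. Put
\[
  S=\partial D\cap\bigcup_jB(\zeta_j,4r_j),\qquad h=\omega_D(\cdot,S).
\]
Then $\Haus^{n-1}(S)\le C\varepsilon r^{n-1}$. By \eqref{eq:cone} and
\eqref{eq:Dahlberg},
\begin{equation}\label{eq:h}
  h\ge c_0\ \text{ on each }D\cap B_j,
  \qquad
  h\le C\sqrt\varepsilon\ \text{ on }\{y\ge r/2\}.
\end{equation}
The gradient estimate for positive harmonic functions gives
\begin{equation}\label{eq:gradient}
  |\nabla h|\le2nh/\delta\quad\text{on }L\cap\Omega.
\end{equation}

\smallskip
\noindent\emph{The barrier.}
On $\R^n\setminus(E\cap L)$ define
\[
  \Psi(x,y)=\log\bigl(1+\varepsilon^{-1/2}h(x,|y|)\bigr),
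  \qquad A=\log\bigl(1+c_0\varepsilon^{-1/2}\bigr).
\]
The function $\Psi$ is continuous, nonnegative, and superharmonic off $L$. By
\eqref{eq:gradient}, the jump of $\partial_y\Psi$ across $L\cap\Omega$ is
\[
  \frac{2\varepsilon^{-1/2}\partial_yh}{1+\varepsilon^{-1/2}h}\le\frac{4n}\delta,
\]
a bound that does not depend on $\varepsilon$. In $B$ we have $\delta<r<R$, so
$q=1/\delta$ there. Since $\Delta v=-q\sigma$, the function $\Psi+4nv$ is
superharmonic in $B\cap\Omega$. Moreover $\Psi\ge A$ on $B_j\setminus(E\cap L)$ for
each $j$, by \eqref{eq:h} and the symmetry of $B_j$.

\smallskip
\noindent\emph{Comparison.}
By \eqref{eq:CDC} there is a measure $\mu$ on $E\cap\cB(\xi,r/2)$ of mass
$\tau r^{n-2}$ such that $p=G_B\mu\le1$. The function $p$ is harmonic in
$B\cap\Omega$, tends to zero on $\partial B$, and satisfies $p\ge c\tau$ on
$\cB(\xi,r/2)$. Each boundary point of $B\cap\Omega$ lies on $\partial B$ or in one
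of the open balls $B_j$. The maximum principle therefore gives
$Ap\le\Psi+4nv$ in $B\cap\Omega$, and so
\[
  Ap\le\Psi+4nM
\]
there. The last inequality also holds on $(B\cap E)\setminus L$, where
$\Psi\ge A$. Evaluate it at a point of $\cB(\xi,r/2)$ whose distance from $L$ is at
least $r/2$. At such a point $\Psi\le C$ by \eqref{eq:h}. We obtain
\[
  c\tau\log\bigl(1+c_0\varepsilon^{-1/2}\bigr)\le C+4nM,
\]
which is the required lower bound for $\varepsilon$.
\end{proof}

\section{Completion of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The complement of $\Omega$ is uniformly perfect with constant $\beta\in(0,1/2)$ if
\begin{equation}\label{eq:UP}
  E\cap\{\beta r\le|z-\xi|\le r\}\ne\emptyset,\qquad\xi\in E,\quad0<r<R.
\end{equation}

\smallskip
\noindent\emph{Both conditions imply uniform perfectness.}
Suppose that \eqref{eq:UP} fails for some $\beta,\xi,r$. Taking a line through
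$\xi$ shows that $\theta(\Omega)\le\beta$. We claim also that
\begin{equation}\label{eq:Hlower}
  H(\Omega)\ge\frac m{4\pi^2},\qquad m=\log\frac1\beta;
\end{equation}
this is a quantitative form of the necessary condition in \cite{Fernandez}.

The map $\chi(w)=\xi+r\sqrt\beta\,e^w$ sends the strip
$|\operatorname{Re}w|<m/2$ onto an annulus in $\Omega$. Since $r<R$ and
$\beta<1/2$, this annulus separates $\Chat\setminus\Omega$. Choose a universal
covering map $F$ with $F(0)=\chi(0)$, and write $\chi=F\circ\psi$ with $\psi(0)=0$.
No nonzero multiple of the core circle is contractible in $\Omega$, so the points
$z_k=\psi(2\pi ik)$ are distinct. By Schwarz--Pick, the hyperbolic distance from
$0$ to $z_k$ is at most $2\pi^2|k|/m$. Thus $|z_k|<1/2$ for $0\le k\le m/(2\pi^2)$.
Follow the segment from $\chi(0)$ toward $\xi$ until it first meets $E$. Its lifts
from these points $z_k$ are disjoint and leave every compact subset of $\D$. Each
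has length at least $1/2$, which proves \eqref{eq:Hlower}.

We may therefore assume \eqref{eq:UP}. For the rest of this proof, constants may
depend on $\beta$.

\smallskip
\noindent\emph{Consequences of uniform perfectness.}
We use three classical facts \cite{BeardonPommerenke,Pommerenke}. Condition
\eqref{eq:UP} is preserved by M\"obius maps, with a new constant depending only
on $\beta$. The logarithmic capacity of $E\cap\cB(\xi,r)$ is at least $cr$ for
$\xi\in E$ and $0<r<R$. Finally, $\rho_\Omega\asymp1/\delta$ if
$\infty\notin\Omega$.

Since $g_{B(\xi,r)}(z,w)\le\log(2r/|z-w|)$, the second fact gives \eqref{eq:CDC}
for $r<R$, with $\tau=\tau(\beta)$. So Section~3 applies to $\Omega\cap\C$. Next,
\begin{equation}\label{eq:rho-q}
  \rho_\Omega\asymp q\quad\text{on }\Omega\cap\C,
\end{equation}
with $q$ as in \eqref{eq:q}. Only the case $\infty\in\Omega$ needs comment. Let
$\xi\in E$ be nearest to $z$, and apply the third fact to the image of $\Omega$
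under $w\mapsto1/(w-\xi)$. This gives
\[
  \rho_\Omega(z)\asymp\frac1{\delta(z)}\sup_{\zeta\in E}\frac{|\zeta-\xi|}{|\zeta-z|},
\]
and the supremum lies between $R/(2R+2\delta(z))$ and $\min\{2,R/\delta(z)\}$.

There is also $t_0=t_0(\beta)\in(0,1/2)$ such that every universal covering map
is injective on $t_0\D$. To see this we may assume $\infty\notin\Omega$. Since
$\rho_\Omega\ge c/\delta$, a loop through $z$ of sufficiently small hyperbolic
length stays in $B(z,\delta(z))$, and is therefore contractible.

\smallskip
\noindent\emph{Lines.}
Suppose that $\theta(\Omega)>0$. Lemma~\ref{lem:sufficient} and \eqref{eq:rho-q}
bound the left side of \eqref{eq:Myrberg} by $C/\theta(\Omega)$. This holds for
finite $a$, and then for $a=\infty$ by Fatou's lemma. Hence
$H(\Omega)\le C/\theta(\Omega)$.

Suppose conversely that $H(\Omega)<\infty$, and consider the middle integral in
\eqref{eq:Myrberg}. The part over $|z|\ge t_0$ is at most $CH(\Omega)$. For
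$t\le t_0$, Theorem~\ref{thm:sharp} applied to the simply connected domain
$F(t\D)$ gives
\[
  \Haus^1\!\left(F^{-1}(L\cap\Omega)\cap t\D\right)\le\pi^2t.
\]
Summing over dyadic annuli, we see that the part over $|z|<t_0$ is at most $C$.
By \eqref{eq:rho-q}, Lemma~\ref{lem:necessary} applies to every line with
$M=C(1+H(\Omega))$. Hence $\theta(\Omega)\ge\exp(-C(1+H(\Omega)))$.

\smallskip
\noindent\emph{Circles.}
Let $T$ be a M\"obius map, and let $E',R'$ be associated with $T(\Omega)$. Let
$\Sigma$ be a line or a circle, and suppose that for some $\theta\in(0,1]$,
\[
  \M_{T\Sigma}(E'\cap\cB(\xi',r'))\ge\theta r',\qquad\xi'\in E',\quad0<r'<R'.
\]
We claim that
\begin{equation}\label{eq:transfer}
  \M_\Sigma(E\cap\cB(\xi,r))\ge c\theta r,\qquad\xi\in E,\quad0<r<R.
\end{equation}
By \eqref{eq:UP}, the set $E\cap\cB(\xi,r/2)$ contains two points at distance at
least $\beta r/2$. One of them, say $\zeta$, is at least $\beta r/4$ away from the
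pole of $T$. Put $t=\beta r/40$ and $k=|T'(\zeta)|$. Then
\[
  \tfrac13k|z-w|\le|T(z)-T(w)|\le3k|z-w|,\qquad z,w\in B(\zeta,4t).
\]
Another use of \eqref{eq:UP} shows that $r':=k\beta t/4<R'$. Now cover
$E\cap\cB(\xi,r)$ by disks $B(x_j,r_j)$ with $x_j\in\Sigma$. If some $r_j\ge t$, there
is nothing to prove. Otherwise the disks meeting $\cB(\zeta,t)$ lie in
$B(\zeta,4t)$, and the corresponding disks $B(T(x_j),3kr_j)$ cover
$E'\cap\cB(T(\zeta),r')$. Thus $\sum r_j\ge\theta\beta t/12$, proving
\eqref{eq:transfer}.

If the lengths are uniformly bounded for lines and circles, then $H(T(\Omega))$
is bounded uniformly in $T$. Hence so is $1/\theta(T(\Omega))$, and we apply
\eqref{eq:transfer} with a map $T$ sending $\Sigma$ to a line. Conversely, suppose
that the covering condition holds for lines and circles. Applying the claim
with the roles of $\Omega$ and $T(\Omega)$ exchanged bounds $1/\theta(T(\Omega))$
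uniformly in $T$. Hence $H(T(\Omega))$ is uniformly bounded, which is the length
estimate for all lines and circles.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mobius}]
Let $K\subset[0,1/2]$ be the symmetric Cantor set whose $k$th generation
consists of $2^k$ intervals of length $2^{-k}/(k+2)$, $k\ge0$. It has length zero,
so $\theta(\Chat\setminus K)=0$ and $\Chat\setminus K$ is not a Hayman--Wu domain.
Let $E\subset\T$ be the image of $K$ under $(z-i)/(z+i)$; then $\diam E\le1$. We
show that $\theta(\Chat\setminus E)>0$.

Give mass $2^{-k}$ to each interval of generation $k$, and let $\mu$ be the
resulting measure transported to $E$. With $\gamma(t)=t\log(e/t)$ and $0<t\le1$,
\[
  \mu(B(z,t))\le C\gamma(t)\quad(z\in\C),
  \qquad
  \mu(B(\xi,t))\ge c\gamma(t)\quad(\xi\in E).
\]
Fix a line $L$, a point $\xi\in E$, and $0<r<1$. For $0<\eta<1/2$, the set
\[
  X=\{z\in\T:\dist(z,L)\le(\eta r)^2\}
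\]
lies in two arcs of length at most $\pi\eta r$. Hence
$\mu(X)\le C\gamma(2\eta r)\le C\gamma(2\eta)\gamma(r)$. We can therefore fix an
absolute constant $\eta$ such that
\[
  \mu(B(\xi,r)\setminus X)\ge cr\log(e/r).
\]
Cover $E\cap\cB(\xi,r)$ by disks centered on $L$; we may assume that their radii
$r_j$ are less than $r$. A disk that meets $E\setminus X$ has $r_j>(\eta r)^2$, so its
measure is at most $Cr_j\log(e/r)$. It follows that $\sum r_j\ge cr$, and
Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:space}]
By Lemmas~\ref{lem:sufficient} and~\ref{lem:necessary} with $R=\infty$, it remains
to derive \eqref{eq:CDC} from \eqref{eq:space}. Both are invariant under
similarities, so take $\xi=0$ and $r=1$. Average \eqref{eq:space} over the
hyperplanes through $0$ and use $\delta(z)\le|z|$. This gives
\[
  v(a):=\int_\Omega G_\Omega(z,a)\,\frac{dz}{|z|^2}\le M,\qquad a\in\Omega,
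\]
where $M$ depends only on $n$ and the supremum in \eqref{eq:space}.

Put $B=B(0,1)$ and $B'=B(0,1/2)$. For $0<\eta<1/2$, let $v_\eta$ be the Green
potential in $B'$ of $|z|^{-2}\mathbf 1_{\{|z|>\eta\}}\,dz$. It is radial and
superharmonic, and on $B(0,\eta)$ it equals its maximum $m_\eta$. Since
$m_\eta\to\infty$ as $\eta\to0$, we can fix $\eta=\eta(n,M)$ with $m_\eta\ge2M$.

Let $K\subset B$ be a compact neighborhood of $E\cap\overline{B'}$, and let $p$ be
its equilibrium potential in $B$. Then $p=1$ in the interior of $K$. The function
$v+m_\eta p-v_\eta$ is superharmonic in $\Omega\cap B'$ and has nonnegative lower
limits on the boundary, so it is nonnegative. Hence $p\ge1/2$ on $B(0,\eta)$.
Integrating against the equilibrium measure of $\cB(0,\eta/2)$ and using the
symmetry of $G_B$, we get
\[
  \Capa(K,B)\ge\tfrac12\Capa\bigl(\cB(0,\eta/2),B\bigr).
\]
Letting $K$ decrease to $E\cap\overline{B'}$ proves \eqref{eq:CDC}.
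\end{proof}

\end{document}
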